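# Puig's finiteness conjecture holds up to $p$-permutation equivalence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the blocks of finite groups with a given defect group fall into finitely many $p$-permutation equivalence classes. The bound is explicit and holds for absolutely indecomposable blocks over every field of characteristic $p$. We also show that a block is $p$-permutation equivalent to its twist by a power of Frobenius that depends only on its defect. The proofs do not use the classification of finite simple groups.

## 1. Introduction

Let $K$ be a field of characteristic $p$. A *block over $K$* means an algebra $A=KGb$, where $G$ is a finite group and $b\in KG$ is a primitive central idempotent of $\overline KG$. This includes all principal blocks, and all blocks if $K$ is algebraically closed.

For blocks $A$ and $B$, let $T^\Delta(A,B)$ be the split Grothendieck group of $p$-permutation $(A,B)$-bimodules that are projective on both sides. Tensor product gives a composition, and $K$-duality gives a map $\gamma\mapsto\gamma^\circ$. A *$p$-permutation equivalence* [BX, BP] is an element $\gamma\in T^\Delta(A,B)$ such that
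$$\gamma\gamma^\circ=[A],\qquad \gamma^\circ\gamma=[B].$$
It sits in the following chain of equivalences of blocks [BY]:
$$\text{splendid Morita}\Rightarrow\text{splendid Rickard}\Rightarrow p\text{-permutation}\Rightarrow\text{functorial over }\mathbb Z\Rightarrow\text{functorial over }\mathbb C.$$
Puig's finiteness conjecture [L2, Conjecture 6.4.2] says that, over an algebraically closed field, the blocks with a given defect group $D$ form finitely many splendid Morita classes. It therefore predicts finiteness at every stage of this chain.

### Previous results

* Puig's conjecture is known for cyclic $D$ [L1], for the Klein four group [CEKL], and for special families of blocks; see [KLTY] for recent work. Known cases of the splendid form of Broué's conjecture give finiteness up to $p$-permutation equivalence for some further abelian $D$.
* For arbitrary $D$, the best result along the chain is due to Bouc and Yılmaz [BY, Theorem 10.6], who proved finiteness up to functorial equivalence over $\mathbb C$. That relation does not imply even a perfect isometry [Y]. On the level of characters, Brauer [Br] showed that there are finitely many possibilities for the generalized decomposition numbers with respect to suitable basic sets.
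* Proofs of Donovan's conjecture, which is finiteness up to Morita equivalence, appear in recent preprints [O1, O2]. However, Morita equivalent blocks need not be $p$-permutation equivalent, as Huang has shown [H].
* Galois conjugate blocks are isotypic (Kessar [K]), but need not be $p$-permutation equivalent (McHugh [M2]).

To my knowledge, finiteness for arbitrary $D$ was open for $p$-permutation equivalence, and even for functorial equivalence over $\mathbb Z$.

### New results

Call $\gamma$ *positive* if the virtual character of each of its Brauer constructions is a genuine character or zero. These are the functions $\chi_{\gamma,U}$ of Section 2.

**Theorem A.** *Let $K$ be any field of characteristic $p$, and let $D$ be a group of order $p^d>1$. The blocks over $K$ with defect groups isomorphic to $D$ can be partitioned into at most*
$$2^{\,p^{23d^2}}$$
*classes such that any two blocks in the same class are related by a positive $p$-permutation equivalence defined over $K$.*

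Since $p$-permutation modules lift uniquely, the same holds over any complete discrete valuation ring with residue field $K$. Composition with $\gamma$ and $\gamma^\circ$ gives inverse isomorphisms between the functors that [BY] attaches to the two blocks, so we obtain the following.

**Corollary.** *Over an algebraically closed field, the blocks with defect group $D$ form finitely many functorial equivalence classes over $\mathbb Z$, and hence over every commutative ring.*

**Theorem B.** *Let $k=\overline{\mathbb F}_p$ and let $kGb$ be a block of defect $d\ge1$. Let $m$ be the multiplicative order of $p$ modulo $\prod_{i=1}^d(p^i-1)^2$. Let $b'$ be obtained by raising the coefficients of $b$ to the power $p^m$. Then there is a positive $p$-permutation equivalence between $kGb$ and $kGb'$.*

Our equivalences are virtual bimodules. We do not prove Puig's conjecture itself.

### Method

Our setup resembles the idea of Bouc and Romero [BR, §5] of splitting a category of finite groups by a locally finite family of idempotents in its center. They apply it, in particular, to the shifted $p$-permutation functors and their idempotents $F_{P,s}$. In our setting these idempotents turn a block into a family of finite-dimensional Hilbert spaces, one for each $p$-group. This is a form of the semisimplicity theorem of [BY].

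The splitting requires complex coefficients, and the problem is to return to $\mathbb Z$. We do so with natural transformations that link the summands, namely generalized decomposition maps. They produce a distinguished spanning family in each Hilbert space. We prove two things about these families:

1. If two blocks have the same Gram matrices and the same Clifford cocycles, then the resulting isometry has integer coefficients (Section 5).
2. For fixed $D$, only finitely many Gram matrices occur (Section 6).

The second step extends Brauer's method of contributions. The first uses the integrality criterion of Boltje and Carman [BC]. McHugh [M1] used that criterion to describe $p$-permutation equivalences by characters of normalizers.

## 2. $p$-permutation modules

Until Section 7 we work over $k=\overline{\mathbb F}_p$. We identify $k$ with the residue field of a fixed maximal ideal of the ring of algebraic integers in $\mathbb C$.

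Let $\Gamma$ be a finite group. We write $c_g$ for conjugation by $g$, and $g_p,g_{p'}$ for the $p$-part and $p'$-part of $g$. For $\theta\in\operatorname{Irr}(\Gamma)$, let $e_\theta\in\mathbb C\Gamma$ be its central idempotent. A central idempotent $f$ of $k\Gamma$ lifts to $\hat f=\sum_{\theta\in\operatorname{Irr}(\Gamma,f)}e_\theta$. Functions on $\Gamma$ are extended linearly to $\mathbb C\Gamma$.

Let $T(\Gamma)$ be the split Grothendieck group of $p$-permutation $k\Gamma$-modules, and put $\mathbb CT(\Gamma)=\mathbb C\otimes T(\Gamma)$. For a $p$-subgroup $U$ and a $p$-regular $s\in N_\Gamma(U)$, let $\tau_{U,s}(M)$ be the value at $s$ of the Brauer character of the Brauer construction $M(U)$. Extend $\tau_{U,s}$ linearly. For $x\in\mathbb CT(\Gamma)$, define a class function on $N_\Gamma(U)$ by
$$\chi_{x,U}(g)=\tau_{U\langle g_p\rangle,\,g_{p'}}(x).$$
We use three standard facts; see [B], [BT] and [L2, Chapter 5].

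**(P1)** The $\tau_{U,s}$ identify $\mathbb CT(\Gamma)$ with the algebra of conjugation-invariant functions on the set of pairs $(U,s)$.

**(P2)** For a $p$-permutation module $M$, the function $\chi_{M,U}$ is the ordinary character of the $p$-permutation lift of $M(U)$.

**(P3)** If $M$ is indecomposable, then $M(U)\neq0$ exactly when $U$ lies in a vertex of $M$. The map $M\mapsto M(U)$ is a bijection from the indecomposable $p$-permutation modules with vertex $U$ to the indecomposable projective $k[N_\Gamma(U)/U]$-modules, up to isomorphism.

We regard $(kG,kH)$-bimodules as $k[G\times H]$-modules by $(g,h)m=gmh^{-1}$. A subgroup of $G\times H$ is *twisted diagonal* if it meets both factors trivially. Equivalently, it has the form
$$\Delta(\iota,\kappa)=\{(\iota(q),\kappa(q)):q\in Q\}$$
for embeddings $\iota:Q\to G$ and $\kappa:Q\to H$. The group $T^\Delta(G,H):=T^\Delta(kG,kH)$ is spanned by the indecomposable $p$-permutation modules with twisted diagonal vertices.

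**Lemma 2.1.**

(a) *[BC] If $x\in\mathbb CT(\Gamma)$ and every $\chi_{x,U}$ is a virtual character, then $x\in T(\Gamma)$.*

(b) *An element $x\in\mathbb CT(G\times H)$ lies in $\mathbb CT^\Delta(G,H)$ if and only if $\tau_{U,s}(x)=0$ whenever $U$ is not twisted diagonal.*

*Proof.* Write $x=\sum x_M[M]$ in the basis of indecomposables. Suppose $U$ is maximal among the vertices of the $M$ with $x_M\ne0$. By (P2) and (P3), $\chi_{x,U}=\sum x_M\Psi_M$, summed over the $M$ with vertex $U$. Here the $\Psi_M$ are the distinct projective indecomposable characters of $N_\Gamma(U)/U$. The decomposition map of this group is surjective. So each of these $x_M$ is the inner product of $\chi_{x,U}$ with a virtual character.

For (a), subtract all terms with integer coefficients. The observation above shows that nothing remains.

In (b), necessity follows from (P3). For sufficiency, subtract all terms with twisted diagonal vertices. If $U$ is not twisted diagonal, neither is any overgroup, so $\chi_{x,U}=0$. Again nothing remains. ∎

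## 3. The splitting and the decomposition maps

### 3.1. Bimodules as operators

Fix a set $\mathcal Q$ of representatives of the isomorphism classes of finite $p$-groups. For $Q\in\mathcal Q$, put
$$X_Q(G)=\{(\iota,g):\ \iota:Q\hookrightarrow G,\ g\in N_G(\iota Q)\},\qquad \deg(\iota,g)=\iota^{-1}c_g\iota\in\operatorname{Aut}(Q).$$
Let $X^0_Q(G)$ be the subset on which $g$ is $p$-regular. The group $G$ acts on both sets by conjugation and preserves degrees.

Let $W_Q(G)$ be the space of $G$-invariant complex functions on $X_Q(G)$, with inner product
$$\langle w,w'\rangle=\frac1{|G|}\sum_{\omega\in X_Q(G)}w(\omega)\overline{w'(\omega)}
=\sum_{\iota}\frac1{|C_G(\iota Q)|}\sum_{g\in N_G(\iota Q)}w(\iota,g)\overline{w'(\iota,g)}.\tag{1}$$
In the last expression, $\iota$ runs over representatives of the conjugacy classes of embeddings. Let $V_Q(G)\subseteq W_Q(G)$ consist of the functions supported on $X_Q^0(G)$.

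Both spaces are graded by the set $\operatorname{Aut}(Q)$, using $\deg$. The group $\operatorname{Aut}(Q)$ also acts on them by $(\beta w)(\iota,g)=w(\iota\beta,g)$.

Two points $(\iota,g)\in X_Q(G)$ and $(\kappa,h)\in X_Q(H)$ have equal degrees exactly when $(g,h)$ normalizes $\Delta(\iota,\kappa)$. For $x\in\mathbb CT^\Delta(G,H)$, define
$$\mathsf k_x\big((\iota,g),(\kappa,h)\big)=\begin{cases}\chi_{x,\Delta(\iota,\kappa)}(g,h)&\text{if the degrees are equal,}\\0&\text{otherwise.}\end{cases}$$
This $G\times H$-invariant kernel determines, and is determined by, the operator
$$x_Q:W_Q(H)\to W_Q(G),\qquad (x_Qw)(\omega)=\frac1{|H|}\sum_{\omega'\in X_Q(H)}\mathsf k_x(\omega,\omega')w(\omega').$$
If exactly one of $g,h$ is $p$-regular, then no twisted diagonal subgroup contains $(g_p,h_p)$, so the kernel vanishes there. Hence $x_Q$ restricts to a map
$$x^0_Q:V_Q(H)\to V_Q(G).$$

We also need Galois twists. Let $F\in\operatorname{Aut}(k)$. For a $p$-regular element $s$ of order $r$, put $s^{[F]}=s^q$, where $F(\zeta)=\zeta^q$ for all $r$-th roots of unity $\zeta\in k$. This operation permutes the $p$-regular elements of any finite group and commutes with homomorphisms. Therefore
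$$(\Phi v)(\iota,s)=v(\iota,s^{[F]})$$
defines a unitary operator on $V_Q(G)$.

Let ${}^FM$ be the module obtained by applying $F$ to the matrix entries of $M$. Extend $x\mapsto{}^Fx$ linearly, and $x\mapsto x^\circ$ conjugate-linearly.

**Proposition 3.1.**

(a) *The map $x\mapsto(x_R^0)_{R\in\mathcal Q}$ is a bijection from $\mathbb CT^\Delta(G,H)$ onto the families of degree-preserving, $\operatorname{Aut}(R)$-equivariant linear maps $V_R(H)\to V_R(G)$.*

(b) *We have $(xy)_R^0=x_R^0y_R^0$, $\ (x^\circ)_R^0=(x_R^0)^*$ and $({}^Fx)_R^0=\Phi x_R^0\Phi^{-1}$.*

*Proof.* (a) Linear maps $V_R(H)\to V_R(G)$ correspond to $G\times H$-invariant kernels on $X_R^0(G)\times X_R^0(H)$. A map preserves degrees exactly when its kernel is supported on pairs of equal degree. It is equivariant exactly when its kernel is invariant under the diagonal action of $\operatorname{Aut}(R)$.

The assignment
$$((\iota,s),(\kappa,s'))\longmapsto(\Delta(\iota,\kappa),(s,s'))$$
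identifies the $\operatorname{Aut}(R)$-orbits of pairs of equal degree with those pairs in (P1) whose subgroup is twisted diagonal and isomorphic to $R$. Now apply (P1) and Lemma 2.1(b).

(b) The first identity is the Brauer character formula [BY, Corollary 2.6]. In our notation, it states that
$$\tau_{\Delta(\iota,\iota''),(s,s'')}(xy)=\frac1{|H|}\sum_{(\kappa,s')}\tau_{\Delta(\iota,\kappa),(s,s')}(x)\,\tau_{\Delta(\kappa,\iota''),(s',s'')}(y),$$
where $(\kappa,s')$ runs over the points of $X^0_R(H)$ of degree $\deg(\iota,s)=\deg(\iota'',s'')$.

The Brauer construction of a $p$-permutation module commutes with duality and with twisting by $F$. On Brauer characters, these operations are complex conjugation and $\varphi(s)\mapsto\varphi(s^{[F]})$. This gives the other two identities. ∎

The projections onto the factors indexed by $R$ give idempotents $z_{R,G}\in\mathbb CT^\Delta(G,G)$ satisfying $z_{R,G}\,x=x\,z_{R,H}$. They form a locally finite orthogonal decomposition of the identity in the center of the category, as in [BR, §5.1]. Inside the shifted functor $(\mathbb Cpp_k)_H$, the factor indexed by $R$ is cut out of $\mathbb CT^\Delta(-,H)$ by the idempotents $F^H_{P,s}$ with $P\cong R$ of [BR, §5.2.2].

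### 3.2. Natural transformations linking the factors

For $Q,R\in\mathcal Q$, let $\mathcal E(Q,R)$ be the set of pairs $e=(j,u)$ such that $j:Q\hookrightarrow R$ has normal image, $u\in R$, and $R=j(Q)\langle u\rangle$. For $\beta\in\operatorname{Aut}(R)$, put $\beta e=(\beta j,\beta(u))$.

Call $\rho\in\operatorname{Aut}(R)$ *$e$-admissible* if it fixes $u$ and stabilizes $j(Q)$. In that case put
$$\rho^e=j^{-1}c_u\rho j\in\operatorname{Aut}(Q).$$
Since $j(Q)$ and $u$ generate $R$, the map $\rho\mapsto\rho^e$ is injective.

Let $X_e(G)\subseteq X_R^0(G)$ consist of the points of $e$-admissible degree, and define
$$\pi_e:X_e(G)\to X_Q(G),\qquad \pi_e(\iota,s)=(\iota j,\iota(u)s).$$
This map is $G$-equivariant and sends degree $\rho$ to degree $\rho^e$. It is injective: $\iota(u)$ and $s$ are the $p$-part and $p'$-part of their product, and $\iota$ is determined by $\iota j$ and $\iota(u)$.

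Define $d_e:W_Q(G)\to V_R(G)$ by setting $d_ew=w\circ\pi_e$ on $X_e(G)$, and $d_ew=0$ elsewhere. For $e=(\mathrm{id}_Q,1)$, this is the orthogonal projection onto $V_Q(G)$.

**Lemma 3.2.**

(a) *We have $\|d_ew\|\le\|w\|$ and $\beta d_e=d_{\beta e}$.*

(b) *If $w$ is homogeneous of degree $\sigma$, then $d_ew$ is homogeneous of the unique admissible degree $\rho$ with $\rho^e=\sigma$. It is zero if there is no such $\rho$.*

(c) *If $d_ew=0$ for all $R$ and all $e\in\mathcal E(Q,R)$, then $w=0$.*

(d) *For every $x\in\mathbb CT^\Delta(G,H)$, we have $d_e\,x_Q=x_R^0\,d_e$.*

*Proof.* Parts (a) and (b) follow from the definitions and the injectivity of $\pi_e$.

(c) Given $(\iota',g)\in X_Q(G)$, choose $R\in\mathcal Q$ and an isomorphism $\iota:R\to\iota'(Q)\langle g_p\rangle$. With $e=(\iota^{-1}\iota',\iota^{-1}(g_p))$, we have $(\iota',g)=\pi_e(\iota,g_{p'})$.

(d) Both sides produce functions supported on $X_e(G)$, since $x_R^0$ preserves degrees. Fix $\omega=(\iota,s)\in X_e(G)$, and suppose $\mathsf k_x(\pi_e\omega,(\kappa',h))\neq0$. By Lemma 2.1(b), the group
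$$U=\Delta(\iota j,\kappa')\langle(\iota(u),h_p)\rangle$$
is twisted diagonal. Its first projection is $\iota(R)$. So $U=\Delta(\iota,\kappa)$ for an embedding $\kappa:R\to H$ with $\kappa j=\kappa'$ and $\kappa(u)=h_p$. As $(s,h_{p'})$ normalizes $U$, the point $(\kappa,h_{p'})$ has the same degree as $\omega$. Thus it lies in $X_e(H)$, and $(\kappa',h)=\pi_e(\kappa,h_{p'})$.

Hence only the points $\pi_e\omega'$ with $\omega'\in X_e(H)$ contribute to $(x_Qw)(\pi_e\omega)$. For $\omega'=(\kappa,s')\in X_e(H)$ we have
$$\mathsf k_x(\pi_e\omega,\pi_e\omega')=\mathsf k_x(\omega,\omega').$$
Indeed, if $\omega$ and $\omega'$ have equal degrees, both sides equal $\tau_{\Delta(\iota,\kappa),(s,s')}(x)$. Otherwise both vanish, because $\rho\mapsto\rho^e$ is injective. Summing over $\omega'$ proves (d). ∎

## 4. Frames and tables

Fix $D$ of order $n=p^d>1$. Let $\mathcal Q_D\subseteq\mathcal Q$ consist of the groups that embed in $D$. Let $A=kGb$ be a block with defect group $D$, and write $b_P=\operatorname{Br}_P(b)\in kC_G(P)$. Recall that $b_P\ne0$ exactly when $P$ is conjugate to a subgroup of $D$.

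A *frame* of $A$ consists of the following choices for each $Q\in\mathcal Q$.

First, choose representatives of the $G$-classes of embeddings $Q\to G$. Consider all pairs $(\iota,\theta)$, where $\iota$ is a representative and $\theta\in\operatorname{Irr}(C_G(\iota Q),b_{\iota Q})$. Enumerate them as $(\iota_i,\theta_i)$, with $i\in I_Q=\{(Q,1),\dots,(Q,h_Q)\}$. The set $I_Q$ is empty unless $Q\in\mathcal Q_D$.

Second, let $N_i$ be the stabilizer of $\theta_i$ in $N_G(\iota_iQ)$. Write $\bar g=\deg(\iota_i,g)$, and let $E_i\le\operatorname{Aut}(Q)$ be the image of $N_i$. Choose a unitary projective representation $\mathcal P_i$ of $N_i$ that affords $\theta_i$ on $C_G(\iota_iQ)$ and satisfies
$$\mathcal P_i(g)\mathcal P_i(g')=\alpha_i(\bar g,\bar g')\mathcal P_i(gg'),$$
where $\alpha_i$ is a normalized $2$-cocycle on $E_i$ with $\alpha_i^{|E_i|}=1$.

Such a choice exists. Clifford theory gives a projective extension whose cocycle is inflated from $E_i$ [I, Theorems 11.2 and 11.7]. Since $|E_i|$ annihilates $H^2(E_i,\mathbb C^\times)$ and $\mathbb C^\times$ is divisible, we can rescale it so that $\alpha_i^{|E_i|}=1$. The matrices then generate a finite group, so they can be made unitary.

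For $i\in I_Q$ and $\sigma\in E_i$, define $w_{i,\sigma}\in W_Q(G)$ by
$$w_{i,\sigma}(\iota_i,g)=\operatorname{tr}\mathcal P_i(g)\quad\text{when }\bar g=\sigma,$$
and by zero on all points not conjugate to one of these. This is well defined because the stabilizer of $\iota_i$ is $C_G(\iota_iQ)$, and conjugation by this group preserves $\operatorname{tr}\mathcal P_i$.

**Lemma 4.1.** *The $w_{i,\sigma}$ are orthonormal, and on $X_Q(G)\times X_Q(G)$ we have*
$$\mathsf k_{[A]}(\omega,\omega')=\sum_{i\in I_Q}\sum_{\sigma\in E_i}w_{i,\sigma}(\omega)\overline{w_{i,\sigma}(\omega')}.$$
*Thus $[A]_Q$ is the orthogonal projection onto their span $W_Q(A)$.*

*Proof.* Vectors with different embeddings or different degrees have disjoint supports. Suppose $\iota_i=\iota_{i'}=\iota$ and $g\in N_i\cap N_{i'}$, and put $C=C_G(\iota Q)$. Schur orthogonality gives
$$\frac1{|C|}\sum_{c\in C}\operatorname{tr}\mathcal P_i(cg)\,\overline{\operatorname{tr}\mathcal P_{i'}(cg)}=\delta_{ii'}\frac{\operatorname{tr}(\mathcal P_i(g)\mathcal P_i(g)^*)}{\theta_i(1)}=\delta_{ii'}.$$
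By (1), this proves orthonormality.

It suffices to check the kernel formula at points $(\iota,g)$ and $(\kappa,h)$ of equal degree, with $\iota$ and $\kappa$ among the representatives. The Brauer construction of $kG$ at $\Delta(\iota,\kappa)$ has basis $\{y\in G:\iota=c_y\kappa\}$. So both sides vanish if $\iota\ne\kappa$.

Suppose $\iota=\kappa$, and put $P=\iota Q$ and $C=C_G(P)$. The Brauer construction of $A$ is $kCb_P$, on which $(g,h)$ acts by $z\mapsto gzh^{-1}$. Its lift has the character of
$$\mathbb CC\,\hat b_P=\bigoplus_{i:\ \iota_i=\iota}\mathbb CC\,e_{\theta_i}.$$
The element $(g,h)$ permutes these summands and stabilizes the $i$-th exactly when $\bar g\in E_i$. In that case
$$\mathcal P_i(gch^{-1})\mathcal P_i(h)=\mathcal P_i(g)\mathcal P_i(c)\qquad(c\in C).$$
So, when the summand is identified with a matrix algebra by $\mathcal P_i$, the element $(g,h)$ acts by $X\mapsto\mathcal P_i(g)X\mathcal P_i(h)^{-1}$. This map has trace $\operatorname{tr}\mathcal P_i(g)\,\overline{\operatorname{tr}\mathcal P_i(h)}$. Now apply (P2). ∎

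It follows that $[A]_R^0$ is the orthogonal projection of $V_R(G)$ onto
$$V_R(A):=V_R(G)\cap W_R(A).$$
This space is zero unless $R\in\mathcal Q_D$.

Let $\Lambda_R$ be the set of *labels* $\lambda=(i,\sigma,e)$, where $i\in I_Q$, $\sigma\in E_i$ and $e\in\mathcal E(Q,R)$ for some $Q\in\mathcal Q_D$. Put
$$v_\lambda=d_ew_{i,\sigma}.$$

**Lemma 4.2.** *The vectors $v_\lambda$, for $\lambda\in\Lambda_R$, span $V_R(A)$.*

*Proof.* Lemma 3.2(d) gives $[A]_R^0v_\lambda=d_e[A]_Qw_{i,\sigma}=v_\lambda$, so they lie in $V_R(A)$. Conversely, any $v\in V_R(A)$ is a linear combination of the $w_{i,\sigma}$ with $i\in I_R$, and $v=d_{(\mathrm{id},1)}v$. ∎

Fix $F\in\operatorname{Aut}(k)$ with $F(b)=b$. For algebraically closed coefficient fields, only the case $F=\mathrm{id}$ will be needed.

**Definition.** The *table* of the frame, relative to $F$, consists of:

* the numbers $h_Q$, the subgroups $E_i\le\operatorname{Aut}(Q)$ and the cocycles $\alpha_i$, for $Q\in\mathcal Q_D$ and $i\in I_Q$;
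* the inner products $\langle v_\lambda,v_\mu\rangle$ and $\langle\Phi v_\lambda,v_\mu\rangle$, for $R\in\mathcal Q_D$ and $\lambda,\mu\in\Lambda_R$.

The first item determines the sets $\Lambda_R$. It therefore makes sense to say that blocks of different groups have equal tables.

## 5. Equal tables give an integral equivalence

**Theorem 5.1.** *Let $A=kGb$ and $B=kHb'$ be blocks with defect groups isomorphic to $D$, and suppose that $F$ fixes $b$ and $b'$. If $A$ and $B$ have frames with equal tables relative to $F$, then there is a positive $p$-permutation equivalence $\gamma\in T^\Delta(A,B)$ with ${}^F\gamma=\gamma$.*

*Proof.* We use primes for the objects attached to $B$.

**Step 1: construction over $\mathbb C$.** The spanning families of Lemma 4.2 have equal Gram matrices. Hence $v'_\lambda\mapsto v_\lambda$ defines an isometry from $V_R(B)$ onto $V_R(A)$. This also holds for $R\notin\mathcal Q_D$, where all the vectors are zero. Composing with the projection $[B]_R^0$ gives a map
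$$\Theta_R:V_R(H)\to V_R(G).$$

By Lemma 3.2(a) and (b), the degrees of the spanning vectors and the action of $\operatorname{Aut}(R)$ on them are determined by their labels. So $\Theta_R$ preserves degrees and is equivariant. Proposition 3.1 gives a unique $\gamma\in\mathbb CT^\Delta(G,H)$ with $\gamma^0_R=\Theta_R$ for all $R$. Since $\Theta_R\Theta_R^*=[A]^0_R$ and $\Theta_R^*\Theta_R=[B]^0_R$, the same proposition gives
$$\gamma\gamma^\circ=[A],\qquad\gamma^\circ\gamma=[B],\qquad[A]\gamma=\gamma=\gamma[B].\tag{2}$$

**Step 2: Galois invariance.** Since $F$ fixes both blocks, $\Phi$ commutes with $[A]^0_R$ and $[B]_R^0$. Equality of the tables gives
$$\langle\Theta_R\Phi v'_\lambda,v_\mu\rangle=\langle\Phi v'_\lambda,v'_\mu\rangle=\langle\Phi v_\lambda,v_\mu\rangle.$$
The $v_\mu$ span $V_R(A)$, so $\Theta_R\Phi=\Phi\Theta_R$ on $V_R(B)$. Both sides vanish on the orthogonal complement of $V_R(B)$. Hence ${}^F\gamma=\gamma$, by Proposition 3.1.

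**Step 3: the full kernel of $\gamma$.** For every $e$, Lemma 3.2(d) gives
$$d_e\gamma_Qw'_{i,\sigma}=\Theta_Rd_ew'_{i,\sigma}=d_ew_{i,\sigma},\qquad d_e\gamma_Q[B]_Q=\Theta_R[B]_R^0d_e=d_e\gamma_Q.$$
By Lemma 3.2(c), it follows that $\gamma_Qw'_{i,\sigma}=w_{i,\sigma}$ and $\gamma_Q=\gamma_Q[B]_Q$. Lemma 4.1 then yields
$$\mathsf k_\gamma(\omega,\omega')=\sum_{i\in I_Q}\sum_{\sigma\in E_i}w_{i,\sigma}(\omega)\overline{w'_{i,\sigma}(\omega')}\tag{3}$$
on all of $X_Q(G)\times X_Q(H)$.

**Step 4: positivity and integrality.** Let $U\le G\times H$ be a $p$-subgroup. Put $Y=N_{G\times H}(U)$ and $\chi=\chi_{\gamma,U}$. We show that $\chi$ is a character or zero.

If $U$ is not twisted diagonal, then $\chi=0$. Otherwise, after conjugation, $U=\Delta(\iota,\kappa)$, where $\iota$ and $\kappa$ are chosen representatives of embeddings of some $Q\in\mathcal Q$. Put
$$Y_0=C_G(\iota Q)\times C_H(\kappa Q)\trianglelefteq Y,\qquad J=\{i\in I_Q:\iota_i=\iota,\ \iota'_i=\kappa\}.$$
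For $i\in J$, the characters $\eta_i=\theta_i\times\overline{\theta'_i}$ of $Y_0$ are irreducible and pairwise distinct. Since $E_i=E'_i$, the stabilizer of $\eta_i$ in $Y$ is
$$Y_i=\{(g,h)\in Y:\deg(\iota,g)\in E_i\}.$$
The two components of an element of $Y$ have equal degrees, and $\alpha_i=\alpha'_i$. So the cocycles cancel in
$$(g,h)\longmapsto\mathcal P_i(g)\otimes\overline{\mathcal P'_i(h)},$$
and this is an ordinary representation of $Y_i$. Its character $\xi_i$ extends $\eta_i$. Let $\dot\xi_i$ be the extension of $\xi_i$ by zero to $Y$. Formula (3) says that
$$\chi=\sum_{i\in J}\dot\xi_i.$$

For $\eta\in\operatorname{Irr}(Y_0)$, define $\chi^\eta(y)=\chi(e_\eta y)$. The last formula gives $\chi^{\eta_i}=\dot\xi_i$, and $\chi^\eta=0$ for every other $\eta$.

Now $\chi$ is a class function on $Y$, because $\gamma\in\mathbb CT(G\times H)$. So the assignment $\eta\mapsto\chi^\eta$ commutes with conjugation by $Y$. Thus $Y$ permutes the $\eta_i$, and permutes the $\dot\xi_i$ in the same way. The sum of these functions over the orbit of $i$ is $\operatorname{Ind}_{Y_i}^Y\xi_i$. Therefore
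$$\chi=\sum_{i\in J/Y}\operatorname{Ind}_{Y_i}^Y\xi_i,$$
which is a character or zero.

By Lemma 2.1(a), $\gamma$ has integer coefficients. By (2), it belongs to $T^\Delta(A,B)$ and is a $p$-permutation equivalence. ∎

## 6. There are finitely many tables

Put
$$a=|\mathrm{GL}_d(\mathbb F_p)|,\qquad \mathfrak o=\mathbb Z[\zeta_{na^2}],$$
where $\zeta_{na^2}$ is a primitive complex root of unity of order $na^2$.

If $|Q|=p^c$ and the Frattini quotient of $Q$ has rank $r$, the Burnside–Hall theorem says that $|\operatorname{Aut}(Q)|$ divides $p^{r(c-r)}|\mathrm{GL}_r(\mathbb F_p)|$. This number divides $|\mathrm{GL}_c(\mathbb F_p)|$. Hence $|\operatorname{Aut}(Q)|$ divides $a$ for every $Q\in\mathcal Q_D$.

**Lemma 6.1.** *Let $P\le G$ be a $p$-subgroup, and let $C_G(P)\le Z\le N_G(P)$ with $|Z:C_G(P)|$ prime to $p$. Every block of $kZ$ occurring in the central idempotent $b_P$ has defect at most $d$.*

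*Proof.* A defect group $S$ of such a block lies in $C_G(P)$ and satisfies $0\ne\operatorname{Br}_S(b_P)=\operatorname{Br}_{PS}(b)$. So $PS$ is conjugate to a subgroup of $D$. ∎

**Proposition 6.2.** *Every inner product in a table lies in $n^{-1}\mathfrak o$, and all its algebraic conjugates have absolute value at most $1$.*

*Proof.* Let $R\in\mathcal Q_D$ and $\lambda,\mu\in\Lambda_R$. Let $v$ be either $v_\lambda$ or $\Phi v_\lambda$. By (1), $\langle v,v_\mu\rangle$ is a sum of terms
$$\frac1{|C|}\sum_{s\in Cs_0}v(\iota,s)\overline{v_\mu(\iota,s)},\tag{4}$$
where $(\iota,s_0)\in X_R^0(G)$, $P=\iota R$ and $C=C_G(P)$. Put $Z=C\langle s_0\rangle$. Steps 1 and 2 show that each such term lies in $n^{-1}\mathfrak o$.

**Step 1.** *There is an $\mathfrak o$-linear combination $\psi$ of Brauer characters of $Z$ such that $v(\iota,s)=\psi(s)$ for every $p$-regular $s\in Cs_0$.*

First let $v=v_\lambda$, with $\lambda=(i,\sigma,e)$, $i\in I_Q$ and $e=(j,u)$. We may assume that $v(\iota,\cdot)$ is not identically zero on $Cs_0$. Then $(\iota,s_0)\in X_e(G)$, and after conjugation we may assume that $\iota j=\iota_i$.

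Put $z=\iota(u)$, $g=zs_0$ and $C_1=C_G(\iota_iQ)$. Then $C\le C_1$ and $\deg(\iota_i,g)=\sigma$. Let $r$ be the order of $\sigma$. We have $\mathcal P_i(g)^r=\epsilon\,\mathcal P_i(g^r)$ with $\epsilon^{|E_i|}=1$. Choose $\zeta$ with $\zeta^r=\epsilon$. Then $\zeta^{a^2}=1$, and
$$cg^l\longmapsto\mathcal P_i(c)\big(\zeta^{-1}\mathcal P_i(g)\big)^l\qquad(c\in C_1,\ l\in\mathbb Z)$$
is an ordinary representation of $L=C_1\langle g\rangle$. Call its character $\tilde\theta$. For $p$-regular $s=cs_0\in Cs_0$ we have $zs=cg$, so
$$v(\iota,s)=\zeta\,\tilde\theta(zs).$$
Both $z$ and $s_0$ are powers of $g$, and $Z\le C_L(z)$. Decomposing the representation into eigenspaces of $z$ expresses $s\mapsto\tilde\theta(zs)$ as a combination of characters of $Z$ whose coefficients are $n$-th roots of unity. This proves the claim for $v_\lambda$.

For $v=\Phi v_\lambda$, apply the case just proved to $(\iota,s_0^{[F]})$, which gives the same group $Z$. If $s\in Cs_0$ is $p$-regular, then $s^{[F]}\in Cs_0^{[F]}$. Precomposition with $s\mapsto s^{[F]}$ permutes the irreducible Brauer characters of $Z$, so the claim follows.

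**Step 2: denominators.** Extend Brauer characters of $Z$ by zero on $p$-singular elements. Define $y:Z\to\mathbb C$ to be $v_\mu(\iota,\cdot)$ on $Cs_0$ and zero elsewhere. Let $\psi_\mu$ be the combination that Step 1 gives for $v_\mu$.

The index $m_0=|Z:C|$ is the order of $\deg(\iota,s_0)$. It is prime to $p$ and divides $a$. We have
$$m_0y=\psi_\mu\sum_{\nu\in\operatorname{Irr}(Z/C)}\overline{\nu(s_0)}\,\nu=\sum_{\varphi\in\operatorname{IBr}(Z)}y_\varphi\varphi,\qquad\text{with }y_\varphi\in\mathfrak o.$$

Since $v_\mu\in W_R(A)$, the definition of the spanning vectors of $W_R(A)$ shows that $y(\hat b_Ps)=y(s)$ for all $s\in Z$. Thus the class function $y$ lies in the span of $\operatorname{Irr}(Z,b_P)$. Taking inner products with projective indecomposable characters shows that $y_\varphi=0$ unless $\varphi$ belongs to a block occurring in $b_P$.

The elementary divisors of the Cartan matrix of a block divide the order of its defect group [N, Chapter 3]. By Lemma 6.1, $n\varphi$ is therefore an integral combination of projective characters whenever $y_\varphi\neq0$. So $nm_0y$ is an $\mathfrak o$-linear combination of projective characters.

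Projective characters have integral inner products with Brauer characters. Hence $nm_0\langle\psi,y\rangle_Z\in\mathfrak o$. The term (4) equals $m_0\langle\psi,y\rangle_Z$, so it lies in $n^{-1}\mathfrak o$.

**Step 3: conjugates.** The values of $w_{i,\sigma}$ are traces of matrices of finite order, so they lie in $\mathbb Q^{\mathrm{ab}}$. Let $\phi\in\operatorname{Gal}(\mathbb Q^{\mathrm{ab}}/\mathbb Q)$. Applied to values of functions, $\phi$ commutes with complex conjugation, with $d_e$ and with $\Phi$. In particular,
$$\|\phi w_{i,\sigma}\|^2=\phi(\|w_{i,\sigma}\|^2)=1.$$
By Lemma 3.2(a) and the unitarity of $\Phi$, both $\phi v$ and $\phi v_\mu$ have norm at most $1$. The Cauchy–Schwarz inequality gives $|\phi\langle v,v_\mu\rangle|\le1$. ∎

**Proposition 6.3.** *At most $2^{p^{23d^2}}$ tables arise from blocks with defect group $D$.*

*Proof.* Put $t=n^d=p^{d^2}$, so that $2\le n\le t$ and $a\le t$. Every subgroup of $D$ can be generated by $d$ elements. Hence, for $Q,R\in\mathcal Q_D$,
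$$|\mathcal Q_D|\le t,\qquad|\operatorname{Hom}(Q,R)|\le t,\qquad|\mathcal E(Q,R)|\le t^2.$$

We first bound $h_Q$. Consider the pairs $(\iota,f)$, where $\iota$ is a representative embedding of $Q$ and $f$ is a block idempotent of $kC_G(\iota Q)$ occurring in $b_{\iota Q}$. These pairs are pairwise non-conjugate under $G$.

Fix a maximal $b$-Brauer pair $(D,f_D)$. By [AB], every $b$-Brauer pair is conjugate to one contained in $(D,f_D)$, and a pair contained in $(D,f_D)$ is determined by its subgroup. So there are at most $|\operatorname{Hom}(Q,D)|\le t$ pairs $(\iota,f)$. By Lemma 6.1 and the Brauer–Feit theorem [BF], each $f$ has at most $n^2/4+1\le t^2$ irreducible characters. Thus $h_Q\le t^3$.

There are consequently at most $t^4$ indices $i$ in total. The total number of labels, over all $R\in\mathcal Q_D$, is at most $t^4\cdot t\cdot t\cdot t^2=t^8$. So a table contains at most $2t^{16}$ inner products.

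The numbers $h_Q$ can be chosen in at most $(t^3+1)^t\le2^{t^4}$ ways. Each pair $(E_i,\alpha_i)$ can be chosen in at most $2^t\,t^{t^2}\le2^{2t^3}$ ways.

By Proposition 6.2, $n$ times an inner product is an element of $\mathfrak o$ whose conjugates all have absolute value at most $n$. Suppose two such elements are congruent modulo $2n+1$. Their difference divided by $2n+1$ is then an algebraic integer whose conjugates all have absolute value less than $1$, so it is zero. Each inner product therefore has at most $(2n+1)^{na^2}\le2^{2t^4}$ possible values.

The binary logarithm of the number of tables is thus at most
$$t^4+2t^7+4t^{20}\le 7t^{20}\le t^{23}.\qquad∎$$

## 7. Proofs of the main theorems

**Proof of Theorem A.** Regard $k$ as a subfield of $\overline K$, and put $k_0=K\cap k$. All central idempotents of $\overline KG$ lie in $kG$. So the idempotent of a block over $K$ lies in $k_0G$ and is a block idempotent of $kG$.

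The group $\operatorname{Gal}(k/k_0)$ is a closed subgroup of $\widehat{\mathbb Z}$, so it has a topological generator $F$. For each block $KGb$ with defect group $D$, choose a frame of $kGb$. Partition the blocks according to their tables relative to $F$. Proposition 6.3 bounds the number of classes. For two blocks in the same class, Theorem 5.1 gives a positive $p$-permutation equivalence $\gamma$ over $k$ with ${}^F\gamma=\gamma$.

It remains to descend $\gamma$. We claim that, for any finite group $\Gamma$, scalar extension identifies the Grothendieck group of $p$-permutation $k_0\Gamma$-modules with $T(\Gamma)^F$. Injectivity is the Noether–Deuring theorem.

For surjectivity, let $M$ be an indecomposable $p$-permutation $k\Gamma$-module. It is a summand of a permutation module. Hence it is a summand of $k\otimes_{k_0}M_0$ for some indecomposable $p$-permutation $k_0\Gamma$-module $M_0$. The quotient of $\operatorname{End}(M_0)$ by its radical is a finite-dimensional division algebra over $k_0$. It is a directed union of finite subrings, so it is a field by Wedderburn's theorem. This field is a finite Galois extension of $k_0$.

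Consequently $k\otimes_{k_0}M_0$ is a sum of pairwise non-isomorphic indecomposables, which $F$ permutes transitively. Its class is the $F$-orbit sum of $[M]$. Such orbit sums span $T(\Gamma)^F$, which proves the claim.

Thus $\gamma$ comes from an element $\gamma_0$ over $k_0$. Scalar extension commutes with tensor products and duals. It also preserves and detects projectivity on either side and membership in a block. By injectivity, $\gamma_0$ satisfies (2). Extending scalars from $k_0$ to $K$ gives the required equivalence. ∎

**Proof of Theorem B.** Choose an automorphism $\phi$ of $\mathbb C$ that fixes all roots of unity of $p$-power order and raises every root of unity of order prime to $p$ to the power $p^m$. On the cyclotomic integers, $\phi$ preserves our maximal ideal and induces $z\mapsto z^{p^m}$ on $k$. So, for every $p$-subgroup $P$, it maps $\operatorname{Irr}(C_G(P),b_P)$ bijectively onto $\operatorname{Irr}(C_G(P),b'_P)$. The blocks $b$ and $b'$ have the same defect groups.

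Apply $\phi$ to a frame of $kGb$, and change bases to make the resulting projective representations unitary. The change of basis affects neither traces nor cocycles. We obtain a frame of $kGb'$ with the same numbers $h_Q$ and the same groups $E_i$. Its table relative to $F=\mathrm{id}$ is obtained by applying $\phi$ to the cocycle values and inner products of the original table.

By Proposition 6.2 and the choice of cocycles, all these numbers lie in $\mathbb Q(\zeta_{na^2})$. The $p'$-part of $na^2$ is $\prod_{i=1}^d(p^i-1)^2$, so the definition of $m$ shows that $\phi$ fixes this field. The two tables are therefore equal, and Theorem 5.1 applies. ∎

## References

[AB] J. Alperin, M. Broué, *Local methods in block theory*, Ann. of Math. 110 (1979), 143–157.

[B] M. Broué, *On Scott modules and $p$-permutation modules: an approach through the Brauer morphism*, Proc. Amer. Math. Soc. 93 (1985), 401–408.

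[BC] R. Boltje, R. Carman, *The orthogonal unit group of the trivial source ring* (2022), Theorem A.

[BF] R. Brauer, W. Feit, *On the number of irreducible characters of finite groups in a given block*, Proc. Nat. Acad. Sci. USA 45 (1959), 361–365.

[BP] R. Boltje, P. Perepelitsky, *$p$-permutation equivalences between blocks of group algebras*, arXiv:2007.09253.

[Br] R. Brauer, *Some applications of the theory of blocks of characters of finite groups I*, J. Algebra 1 (1964), 152–167.

[BR] S. Bouc, N. Romero, *The center of a Green biset functor*, Pacific J. Math. 303 (2019), 459–490.

[BT] S. Bouc, J. Thévenaz, *The primitive idempotents of the $p$-permutation ring*, J. Algebra 323 (2010), 2905–2915.

[BX] R. Boltje, B. Xu, *On $p$-permutation equivalences: between Rickard equivalences and isotypies*, Trans. Amer. Math. Soc. 360 (2008), 5067–5087.

[BY] S. Bouc, D. Yılmaz, *Diagonal $p$-permutation functors, semisimplicity, and functorial equivalence of blocks*, Adv. Math. 411 (2022), 108799; arXiv:2201.12645.

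[CEKL] D. Craven, C. Eaton, R. Kessar, M. Linckelmann, *The structure of blocks with a Klein four defect group*, Math. Z. 268 (2011), 441–476.

[H] X. Huang, *Morita equivalent blocks with an endotrivial source that are not globally isotypic*, arXiv:2608.31083.

[I] I. M. Isaacs, *Character Theory of Finite Groups*, Academic Press, 1976.

[K] R. Kessar, *On isotypies between Galois conjugate blocks*, arXiv:1010.5115.

[KLTY] S. Koshitani, C. Lassueur, İ. Tuvay, D. Yılmaz, *Maximal defect 2-blocks with dihedral defect groups up to splendid Morita equivalence*, arXiv:2611.22560.

[L1] M. Linckelmann, *The isomorphism problem for cyclic blocks and their source algebras*, Invent. Math. 125 (1996), 265–283.

[L2] M. Linckelmann, *The Block Theory of Finite Group Algebras*, Vols. I and II, Cambridge University Press, 2018.

[M1] J. R. McHugh, *Coherence conditions for the characters of trivial source modules and strong isotypies*, arXiv:2310.10880.

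[M2] J. R. McHugh, *Isotypic blocks of finite groups algebras that are not $p$-permutation equivalent*, arXiv:2506.03446.

[N] G. Navarro, *Characters and Blocks of Finite Groups*, Cambridge University Press, 1998.

[O1] OpenAI, *Donovan's Conjecture over Algebraically Closed Fields*, preprint, September 2026, github.com/openai/math.

[O2] OpenAI, *Integral Donovan Finiteness over Witt Vectors*, preprint, September 2026, github.com/openai/math.

[Y] D. Yılmaz, *A note on blocks of finite groups with TI Sylow $p$-subgroups*, arXiv:2401.08580.
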